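\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\restr}{\mathbin{\vrule height 1.6ex depth 0pt width
0.13ex \vrule height 0.13ex depth 0pt width 1.3ex}}

\title{The classification of $3$-uniform measures}
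\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Radon measure on $\R^n$ is $m$-uniform if it gives mass $cr^m$ to every ball of radius $r$ centered on its support. Such measures are the blow-ups that arise in the density problem. They were classified in 1987, by Preiss for $m\le 2$ and by Kowalski and Preiss in codimension one.

We settle the next case, $m=3$, in every codimension. We prove that every $3$-uniform measure is a cone. Together with Nimer's description of the conical examples, this shows that the $3$-uniform measures are, up to isometries and constant factors, the surface measures of the sets
$$
\{(X,|X|\zeta): X\in\R^3,\ \zeta\in Z\},
$$
where $Z$ is a set of $N$ vectors, each of which has inner products $N-1,N-3,\dots,1-N$ with the elements of $Z$.

In particular, each $\R^n$ carries only finitely many $3$-uniform measures up to isometries and constant factors, and the smooth ones are flat. We apply this to describe the tangents, at every point, of a measure whose $3$-dimensional density with respect to a continuous family of ellipses exists locally uniformly.
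\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns a question that the solution of the density problem left open: which measures on $\R^n$ assign the same mass $cr^m$ to all balls of radius $r$ centered on their support?

A nonzero Radon measure with this property is called \emph{$m$-uniform}. If a measure has positive and finite $m$-density almost everywhere, then its tangent measures at almost every point are $m$-uniform. This observation underlies Marstrand's theorem that $m$ must be an integer \cite{marstrand} and Preiss' theorem that the measure must be rectifiable \cite{preiss}. Casey, Goering, Toro, and Wilson \cite[Theorem 4.1]{cgtw} showed that the same blow-ups appear when balls are replaced by ellipses that vary arbitrarily from point to point.

The obvious examples are the \emph{flat} measures $c\cH^m\restr V$, where $V$ is an $m$-plane. Preiss proved that there are no others when $m\le2$. However, surface measure on the light cone
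\begin{equation}\label{e:kp}
\{x\in\R^4: x_4^2=x_1^2+x_2^2+x_3^2\}
\end{equation}
is $3$-uniform. Kowalski and Preiss \cite{kp} showed that in codimension one the only non-flat examples are the products of \eqref{e:kp} with $\R^{m-3}$. The classification in higher codimension has remained open for every $m\ge3$, see \cite[Chapter 10]{delellis}.

Several general properties are known. The support of a uniform measure is a real analytic variety \cite{kirchheim}, it is uniformly rectifiable \cite{tolsa}, and its singular set has dimension at most $m-3$ \cite{nimer17}. A uniform measure has a unique tangent at infinity, which is a cone, and if this cone is flat then the measure is flat \cite{preiss}. Pigati \cite{pigati} recently gave a new proof of the last statement and made it quantitative. The theorem of Kowalski and Preiss is an important tool in the regularity theory of asymptotically optimally doubling measures \cite{dkt,ptt,lewis,badgerlewis}.

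\subsection{Uniform measures of dimension three}

We call a measure $\mu$ \emph{conical} with vertex $v$ if $\mu(v+rE)=r^m\mu(v+E)$ for all $r>0$ and all Borel sets $E$. Nimer \cite{nimer22} described the conical $3$-uniform measures and found infinitely many new ones. Her description can be put as follows.

\begin{definition}
A set $Z\subset\R^{k}$ with $N$ elements is \emph{layered} if, for every $\zeta\in Z$, the $N$ numbers $\zeta\cdot\zeta'$, $\zeta'\in Z$, are $N-1,N-3,\dots,1-N$ in some order. For such a set we put
$$
\cC_Z=\{(X,|X|\zeta):X\in\R^3,\ \zeta\in Z\}\subset\R^{3+k},\qquad \lambda_Z=\cH^3\restr\cC_Z .
$$
\end{definition}

The set $Z=\{0\}$ gives a plane and $Z=\{\pm1\}$ gives \eqref{e:kp}. More generally, the $2^k$ points
\begin{equation}\label{e:box}
\big(\pm1,\pm\sqrt2,\pm2,\dots,\pm2^{(k-1)/2}\big)
\end{equation}
form a layered set. These yield Nimer's examples.

\begin{theorem}[\cite{nimer22}]\label{t:nimer}
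A measure on $\R^n$ which is conical with vertex $0$ is $3$-uniform if and only if, up to an orthogonal transformation and a constant factor, it equals $\lambda_Z$ for a layered set $Z\subset\R^{n-3}$.
\end{theorem}

This leaves the possibility of $3$-uniform measures that are only asymptotic to a cone. For instance, the vertex might be smoothed out, as happens for minimal cones, or it might split into several milder singularities. Our main theorem rules this out.

\begin{theorem}\label{t:main}
Every $3$-uniform measure on $\R^n$ is conical. Consequently, for a Radon measure $\mu$ on $\R^n$ the following are equivalent:
\begin{enumerate}
\item $\mu$ is $3$-uniform.
\item There are a constant $c>0$ and a layered set $Z\subset\R^{n-3}$ such that $\mu$ is the image of $c\lambda_Z$ under an isometry of $\R^n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:finite}
\begin{enumerate}
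\item The support of a non-flat $3$-uniform measure has exactly one singular point.
\item For each $n$ there are, up to isometries and constant factors, only finitely many $3$-uniform measures on $\R^n$.
\item On $\R^5$ there are exactly three. They are given by $Z=\{0\}$, $Z=\{(\pm1,0)\}$, and $Z=\{(\pm1,\pm\sqrt2)\}$.
\end{enumerate}
\end{corollary}

\begin{remark}
For each $N$, listing the layered sets is a finite problem: one tests finitely many integer matrices for positive semidefiniteness. We do not know whether every layered set is congruent to one of the sets \eqref{e:box}. We also do not know whether $m$-uniform measures are conical when $m\ge4$. Our proof uses both that $3$ is odd and the explicit form of the cones in Theorem \ref{t:nimer}.
\end{remark}

\subsection{Densities and tangents}

The density theorems of \cite{preiss,cgtw} describe tangents at almost every point. If the density exists locally uniformly, Theorem \ref{t:main} describes them at every point. Following \cite{cgtw}, given $\Lambda:\R^n\to GL(n,\R)$ we let $B_\Lambda(x,r)=x+\Lambda(x)B(0,r)$. We write $\Tan_\Lambda(\mu,x)$ for the set of nonzero weak-$*$ limits of the measures $E\mapsto c_i\mu(x+r_i\Lambda(x)E)$, where $c_i>0$ and $r_i\downarrow0$.

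\begin{corollary}\label{c:tangents}
Let $\Lambda$ be continuous and let $\mu$ be a Radon measure on $\R^n$. Suppose that, as $r\downarrow0$, the ratios $r^{-3}\mu(B_\Lambda(x,r))$ converge locally uniformly on $\spt\mu$ to a positive continuous function. Then for every $x\in\spt\mu$ there is a layered set $Z$ such that each element of $\Tan_\Lambda(\mu,x)$ is a multiple of an orthogonal image of $\lambda_Z$.
\end{corollary}

For related results in $\R^4$ with $\Lambda$ the identity, see \cite{lewis,badgerlewis}.

\subsection{The method}

Let $\mu$ be $3$-uniform, let $\lambda$ be its tangent at infinity, and let $V$ be the linear span of $\spt\lambda$. We start from Preiss' expansion of the Gaussian moments of $\mu$. In Section \ref{s:expansion} we read it as a formal expansion in polar coordinates,
$$
\mu\sim4\pi\sum_{\kappa\ge0}t^{2-\kappa}\,dt\otimes\sigma_\kappa\qquad (t\to\infty),
$$
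whose leading term is $\lambda$. The goal is to show that, after a translation, $\sigma_\kappa=0$ for all $\kappa\ge1$. The argument takes place entirely at the level of moments and needs no regularity theory for $\spt\mu$.

Two kinds of deformation of $\lambda$ must be excluded. Those inside $V$ are seen by the linearized equations. We solve these equations in Section \ref{s:inside} and find only translations. Those orthogonal to $V$ are invisible to first order, which is also the difficulty in Preiss' theorem on flatness at infinity. Because $3$ is odd, they can begin at only two orders. In Section \ref{s:transverse} we exclude both by showing that the second order equations are incompatible with the positive definiteness of a correlation function.

\section{Background and preliminaries}

We write $B_r=B(0,r)$, and $T_{x,r}[\mu](E)=\mu(x+rE)$. The notation $A\lesssim B$ means $A\le CB$ for a constant $C$ that is independent of the point or scale under consideration.

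\subsection{Uniform measures}

The following results are due to Preiss \cite[Section 3]{preiss}. See also \cite[Chapter 6 and Proposition 7.7]{delellis}.

\begin{theorem}\label{t:preiss}
Let $\mu$ be an $m$-uniform measure on $\R^n$.
\begin{enumerate}
\item As $r\to\infty$, the measures $r^{-m}T_{0,r}[\mu]$ converge weakly-$*$ to an $m$-uniform measure $\lambda$ which is conical with vertex $0$. If $\lambda$ is flat, or if $m\le2$, then $\mu$ is flat.
\item For every polynomial $f$, the function
$$
s\mapsto s^{m/2}\int f(y)e^{-s|y|^2}\,d\mu(y)
$$
has an asymptotic expansion to all orders, as $s\downarrow0$, in integer powers of $s$.
\end{enumerate}
\end{theorem}

Part (2) is usually stated when $0\in\spt\mu$. The general case follows by translating and expanding the factor $e^{2sv\cdot y-s|v|^2}$ in its Taylor series. The remainders are controlled by the bound $\mu(B_r)\lesssim r^m$.

\subsection{Moments and Legendre series}

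Let $P_\ell$ be the Legendre polynomial of degree $\ell$, normalized by $P_\ell(1)=1$. It has the parity of $\ell$, and all of its derivatives at $1$ are nonnegative. We use the Funk--Hecke formula in the following form. If $Y$ is a spherical harmonic of degree $\ell$ on $\St^2$, then its average over the circle $\{\omega':\omega\cdot\omega'=c\}$ is $P_\ell(c)Y(\omega)$.

The next two lemmas are classical.

\begin{lemma}\label{l:moments}
Let $f\in L^1(0,1)$ and $0<t<1$. If $\int_0^1f(u)u^{k}\,du=O(t^k)$ as $k\to\infty$ through even integers, then $f=0$ a.e.\ on $(t,1)$.
\end{lemma}

\begin{proof}
Consider the Cauchy transform of the image of $f\,du$ under $u\mapsto u^2$. Its Laurent series at infinity converges outside the disc of radius $t^2$. So it extends analytically across $(t^2,1]$, and the Stieltjes inversion formula gives the claim.
\end{proof}

\begin{lemma}\label{l:legendre}
Let $F=\sum_\ell\alpha_\ell P_\ell$ with $\alpha_\ell\ge0$ and $\sum_\ell\alpha_\ell<\infty$. If $F$ is smooth on some interval $(1-\epsilon,1]$, then $F^{(k)}(1)\ge0$ for all $k$.
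\end{lemma}

\begin{proof}
Each $P_\ell(\cos\phi)$ is a cosine polynomial with nonnegative coefficients. Thus $F(\cos\phi)$ is the Fourier transform of a finite positive measure on $\mathbb Z$. Since it is smooth near $\phi=0$, this measure has finite moments of all orders. The series can therefore be differentiated termwise at $\phi=0$, and hence at $c=\cos\phi=1$.
\end{proof}

\section{Expansions at infinity}\label{s:expansion}

Throughout Sections \ref{s:expansion}--\ref{s:transverse}, $\mu$ is a $3$-uniform measure with support $M$. We normalize it so that $\mu(B(x,r))=\frac43\pi r^3$ for $x\in M$. Let $\lambda$ be as in Theorem \ref{t:preiss}, and put
$$
\cC=\spt\lambda,\qquad \Sigma=\cC\cap\St^{n-1}.
$$
In polar coordinates $\lambda=4\pi t^2dt\otimes\sigma$, where $\sigma$ is a probability measure with support $\Sigma$.

\subsection{The coefficients of the expansion}

Define
$$
\cG_s(f)=\Big(\frac s\pi\Big)^{3/2}\int f(y)e^{-s|y|^2}\,d\mu(y).
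$$
If $f$ is a homogeneous polynomial of degree $d$, then $|\cG_s(f)|\lesssim s^{-d/2}$. By Theorem \ref{t:preiss}(2), we can therefore define numbers $\sigma_\kappa(f)$ by
\begin{equation}\label{e:expansion}
\cG_s(f)\sim\sum_{\substack{\kappa\ge0\\ \kappa\equiv d\ (\mathrm{mod}\ 2)}}\gamma_{d-\kappa}\,\sigma_\kappa(f)\,s^{(\kappa-d)/2},\qquad \gamma_j=\frac{\Gamma\big(\frac{j+3}2\big)}{\Gamma\big(\frac32\big)} .
\end{equation}
Note that $\gamma_j$ is finite and nonzero for every even integer $j$. We set $\sigma_\kappa(f)=0$ if $\kappa\not\equiv d \pmod 2$, and we extend $\sigma_\kappa$ linearly to all polynomials. We write $\sigma_\kappa^y$ when the functional acts in the variable $y$.

\begin{lemma}\label{l:sigma}
The functionals $\sigma_\kappa$ have the following properties.
\begin{enumerate}
\item $\sigma_0(f)=\int f\,d\sigma$, and $\sigma$ is invariant under $y\mapsto-y$.
\item $\sigma_\kappa(|y|^2f)=\sigma_\kappa(f)$.
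\item Suppose that $Q=\sum_iQ_i$ vanishes on $M$, where $Q_i$ is homogeneous of degree $D-i$. Then $\sum_{i=0}^\kappa\sigma_{\kappa-i}(fQ_i)=0$ for every polynomial $f$ and every $\kappa$.
\item Translating $\mu$ by $v\in\R^n$ adds to $\sigma_1(f)$ the quantity
$$
\int\Big(\big(v-(v\cdot y)y\big)\cdot\nabla f-2(v\cdot y)f\Big)\,d\sigma(y).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $f$ is homogeneous of degree $d$. Theorem \ref{t:preiss}(1) gives $s^{d/2}\cG_s(f)\to\gamma_d\int f\,d\sigma$. When $d$ is odd, \eqref{e:expansion} shows that this limit is zero. This proves (1).

For (2), integrate the expansion of
$$
s^{-3/2}\cG_s(|y|^2f)=-\partial_s\big(s^{-3/2}\cG_s(f)\big)
$$
term by term, and use $\gamma_{j+2}=\frac{j+3}2\gamma_j$.

For (3), take the coefficient of $s^{(\kappa-d-D)/2}$ in the identity $\cG_s(fQ)=0$. All the terms carry the same factor $\gamma_{d+D-\kappa}$.

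Finally, translation replaces $\cG_s(f)$ by
$$
\cG_s\big(f(y+v)e^{-2sv\cdot y-s|v|^2}\big)=\cG_s(f)+\cG_s\big(v\cdot\nabla f-2s(v\cdot y)f\big)+O(s^{1-d/2}).
$$
So $\sigma_1(f)$ increases by $\int(v\cdot\nabla f-(d+2)(v\cdot y)f)\,d\sigma$. Euler's identity $y\cdot\nabla f=df$ now gives (4).
\end{proof}

Next we record Preiss' polynomial identities in this notation. For even $K\ge0$ and $0\le\kappa\le K$, let
$$
\beta_\kappa(K)=\frac{K(K-1)\cdots(K-\kappa+1)}{(K+1)(K-1)\cdots(K+3-2\kappa)},
$$
with $\kappa$ factors in both the numerator and the denominator. Define
\begin{align*}
q_K(x)&=\int(x\cdot y)^K\,d\sigma(y)-\frac{|x|^K}{K+1},\\
Q_{K,\kappa}(x)&=\beta_\kappa(K)\,\sigma^y_\kappa\big((x\cdot y)^{K-\kappa}\big)\qquad(1\le\kappa\le K).
\end{align*}

\begin{lemma}\label{l:poly}
For every even $K$, the polynomial $Q_K=q_K+\sum_{\kappa=1}^KQ_{K,\kappa}$ vanishes on $M$.
\end{lemma}

\begin{proof}
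If $x\in M$, then $(s/\pi)^{3/2}\int e^{-s|y-x|^2}d\mu(y)=1$. Equivalently, $\cG_s(e^{2sx\cdot y})=e^{s|x|^2}$. Expand the exponentials. The terms $(2s\,x\cdot y)^k/k!$ with $k>K$ contribute $O(s^{(K+1)/2})$ in total. Comparing the coefficients of $s^{K/2}$ gives
$$
\sum_{\kappa=0}^K\frac{2^{K-\kappa}\gamma_{K-2\kappa}}{(K-\kappa)!}\,\sigma_\kappa^y\big((x\cdot y)^{K-\kappa}\big)=\frac{|x|^K}{(K/2)!}.
$$
Now divide by $2^K\gamma_K/K!=(K+1)/(K/2)!$.
\end{proof}

Applying Lemma \ref{l:poly} to $\lambda$ shows that $q_K=0$ on $\Sigma$. Since $\sigma$ is symmetric, this determines all the moments of $x\cdot y$, and so
\begin{equation}\label{e:archimedes}
\text{for each $x\in\Sigma$, the law of $x\cdot y$ under $d\sigma(y)$ is uniform on $[-1,1]$.}
\end{equation}
Conversely, suppose $|x|=1$ and $q_K(x)=0$ for all even $K$. Then $x\cdot y$ is uniform on $[-1,1]$, so it takes values arbitrarily close to $1$, and $x\in\Sigma$. Hence
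\begin{equation}\label{e:zeroset}
\cC=\{x\in\R^n:q_K(x)=0\text{ for all even }K\}.
\end{equation}

\subsection{The tangent at infinity}

We include a short proof of Nimer's theorem, since we need it in exactly the form stated above. As in \cite{nimer22}, the first step is to show that $\Sigma$ is umbilic.

\begin{proof}[Proof of Theorem \ref{t:nimer}]
The measure $\lambda(B(tx,r))$ depends only on $t$, $r$, and the law of $x\cdot y$. Hence a cone is $3$-uniform as soon as it satisfies \eqref{e:archimedes}. By Archimedes' theorem, a linear function is uniformly distributed on a round $2$-sphere. It follows that \eqref{e:archimedes} holds for $\lambda_Z$ whenever $Z$ is layered.

Conversely, let $\lambda$ be conical and $3$-uniform. By \eqref{e:zeroset}, $\Sigma$ is a compact real algebraic set. By \eqref{e:archimedes}, $\sigma(B(x,r))=r^2/4$ for $x\in\Sigma$ and $r\le2$. So $\sigma$ is carried by the finitely many $2$-dimensional strata of $\Sigma$, and there it equals $\cH^2/4\pi$.

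A small ball centered on a smooth surface in $\R^n$ cuts out the area
$$
\pi r^2+\frac{\pi}{32}\big(2|\mathrm{II}|^2-|\operatorname{tr}\mathrm{II}|^2\big)r^4+o(r^4),
$$
where $\mathrm{II}$ is the second fundamental form \cite{karp,kp}. The coefficient of $r^4$ vanishes only at umbilic points. Thus the strata are totally umbilic. Since $\Sigma$ is compact and algebraic, it is a finite union of round $2$-spheres $S_1,\dots,S_N$. They are disjoint, because a common point would have too large a density.

Let $S_j$ have center $\xi_j$ and radius $r_j$. It is parallel to a $3$-dimensional subspace $V_j$, and $\xi_j\perp V_j$. Let $\pi_j$ be the orthogonal projection onto $V_j$. For $x\in\Sigma$, the function $y\mapsto x\cdot y$ pushes $\sigma\restr S_j$ forward to the mass $r_j^2$ spread uniformly on
$$
I_j(x)=\big[x\cdot\xi_j-r_j|\pi_jx|,\ x\cdot\xi_j+r_j|\pi_jx|\big].
$$
By \eqref{e:archimedes} its density is at most $\frac12$. This means that $|\pi_jx|\ge r_j$.

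Let $S_i$ have the smallest radius $\rho$. For $x\in S_i$ we have $I_i(x)=[1-2\rho^2,1]$, with density exactly $\frac12$. Suppose we have found $L$ of the spheres, all translates of $S_i$, whose intervals do not depend on $x\in S_i$ and tile $[t,1]$ with density $\frac12$. Here $t=1-2L\rho^2$. Suppose also that $t>-1$.

For each remaining sphere, $\max I_j(x)\le t$ on $S_i$, and for each $x\in S_i$ equality holds for some $j$. The functions $\max I_j$ are real analytic on $S_i$. So one of them is identically equal to $t$. For this $j$, let
$$
y(x)=\xi_j+r_j\frac{\pi_jx}{|\pi_jx|}
$$
be the point of $S_j$ with $x\cdot y(x)=t$. Then $x$ maximizes $x'\mapsto x'\cdot y(x)$ on $S_i$. The maximizer is unique because $\pi_iy(x)\neq0$. Thus $x\mapsto y(x)$ is a continuous injection of $S_i$ into $S_j$, and it is onto by invariance of domain.

Consequently, for each unit vector $\omega'\in V_j$ there is a point $x=\xi_i+\rho\omega\in S_i$ with
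$$
\rho\le r_j\le|\pi_jx|=\xi_i\cdot\omega'+\rho\,\omega\cdot\omega'.
$$
When $\xi_i\cdot\omega'\le0$, this forces $r_j=\rho$ and $\omega=\omega'$. Such $\omega'$ span $V_j$, so $V_j=V_i$. Hence $S_j$ is a translate of $S_i$, and $I_j(x)=[t-2\rho^2,t]$ with density $\frac12$.

The process stops when $t=-1$, and by then it has used all the spheres. So $N\rho^2=1$ and all the spheres are translates of one another. In particular, the argument applies to every $i$. The products $\xi_i\cdot\xi_j$ are the midpoints of the intervals, which says that $Z=\{\xi_j/\rho\}$ is layered.
\end{proof}

If $N=1$, then $\mu$ is flat by Theorem \ref{t:preiss}. From now on we assume $N\ge2$. We split
$$
\R^n=\R^3\times H\times V^\perp,\qquad H=\operatorname{span}\{\xi_j\},\qquad V=\R^3\times H,
$$
and write $y=(X,h,z)$ and $y'=(X,h)$. We let $\R[V]$ denote the polynomials that do not depend on $z$. In these coordinates
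$$
S_j=\{(\rho\omega,\xi_j):\omega\in\St^2\},\qquad\rho^2=1/N .
$$
By symmetry, $-S_j=S_{\bar\jmath}$ for an index $\bar\jmath\ne j$. In particular $N$ is even.

For $x=(\rho\omega,\xi_i)$ and $y=(\rho\omega',\xi_j)$ we write
\begin{equation}\label{e:uc}
u=x\cdot y,\qquad c=\omega\cdot\omega',\qquad\text{so that}\qquad u=\xi_i\cdot\xi_j+\frac cN .
\end{equation}
Let $u_L=1-2L/N$. For fixed $i$, each of the $N$ intervals $(u_{L+1},u_L)$ comes from exactly one sphere $S_j$. We call these intervals \emph{layers}. The \emph{top layer} $(u_1,1)$ comes from $j=i$, and on it $1-c=N(1-u)$.

The vectors of $V$ that are normal to $\cC$ at $x\in S_i$ are the vectors
$$
\theta^\perp=\theta-(\theta\cdot x)x,\qquad\theta\in H.
$$
For $y\in S_j$ they satisfy
\begin{equation}\label{e:normal}
\theta^\perp\cdot y=\theta\cdot\xi_j-(\theta\cdot\xi_i)u .
\end{equation}

\begin{lemma}\label{l:nondeg}
There is a $K_0$ such that, for all $y'\in V\setminus\{0\}$,
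$$
\dist(y',\cC)\lesssim\sum_{K\le K_0}|y'|^{1-K}|q_K(y')|.
$$
\end{lemma}

\begin{proof}
By homogeneity, \eqref{e:zeroset}, and compactness, it suffices to show that at each $x\in\Sigma$ the gradients $\nabla q_K(x)$ span the normal space of $\cC$ in $V$. Suppose that
$$
\theta^\perp\cdot\nabla q_K(x)=K\int(x\cdot y)^{K-1}\,\theta^\perp\cdot y\,d\sigma(y)=0
$$
for all even $K$. By \eqref{e:normal}, $\theta^\perp\cdot y$ is an odd, piecewise linear function of $u$. Its odd moments vanish, so it is zero. Then $\theta\cdot\xi_j=0$ for all $j$, and $\theta=0$.
\end{proof}

\subsection{The first nonzero coefficients}

Since $\sigma_0(|z|^2)=0$ and $|z|^2$ is even, we may define
$$
a=\inf\{k\ge1:\sigma_{2k}(|z|^2)\ne0\}\in\{1,2,\dots,\infty\}.
$$
Heuristically, $|z|$ has size $|y|^{1-a}$ on $M$.

\begin{lemma}\label{l:a}
Either $a\in\{1,2\}$ and $\sigma_{2a}(|z|^2)>0$, or else $a=\infty$ and $M\subset V$.
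\end{lemma}

\begin{proof}
If $a\le2$, the leading term of the nonnegative function $\cG_s(|z|^2)$ is $\gamma_{2-2a}\sigma_{2a}(|z|^2)s^{a-1}$, and $\gamma_{2-2a}>0$. If $a\ge3$, then $\cG_s(|z|^2)=O(s^2)$. This says that
$$
\int|z|^2e^{-s|y|^2}d\mu=O(s^{1/2}).
$$
Letting $s\downarrow0$ gives $z=0$ on $M$.
\end{proof}

\begin{lemma}\label{l:orders}
The following hold.
\begin{enumerate}
\item If $\kappa<a$, then $\sigma_\kappa$ vanishes on monomials of degree $1$ in $z$. If $\kappa<2a$, it vanishes on monomials of degree at least $2$ in $z$.
\item If $a<\infty$ and $f$ is homogeneous and vanishes on $\Sigma$, then $\sigma_{2a}(|z|^2f)=0$.
\item Suppose that $1\le\kappa\le2a$ and that $\sigma_1,\dots,\sigma_{\kappa-1}$ vanish on $\R[V]$. Then $\sigma_\kappa(f)=0$ for every homogeneous $f\in\R[V]$ such that $f$ and $\nabla f$ vanish on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a bounded function $\varphi$ on $M$, write $\varphi=O_\kappa$ if
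$$
R^{\kappa-3}\int_{B_{2R}\setminus B_R}|\varphi|\,d\mu
$$
stays bounded as $R\to\infty$, and write $\varphi=o_\kappa$ if it tends to zero. We claim that
\begin{equation}\label{e:criterion}
\text{if $f$ is homogeneous of degree $d$ and $f/|y|^d=o_\kappa$, then $\sigma_\kappa(f)=0$.}
\end{equation}
Indeed, by Lemma \ref{l:sigma}(2) we may multiply $f$ by a power of $|y|^2$ and assume that $d>\kappa$. Summing over dyadic annuli then gives $\cG_s(f)=o(s^{(\kappa-d)/2})$.

Let $\hat z=z/|y|$. If $a=\infty$, then $\hat z=0$ on $M$. Otherwise $\cG_s(|z|^2)=O(s^{a-1})$ gives $|\hat z|^2=O_{2a}$, and Cauchy--Schwarz gives $|\hat z|=O_a$. Now (1) follows from \eqref{e:criterion}.

By Lemma \ref{l:poly}, $q_K(y/|y|)\to0$ as $y\to\infty$ in $M$. By \eqref{e:zeroset}, it follows that $\dist(y/|y|,\Sigma)\to0$. So in (2) we have $|\hat z|^2f/|y|^d=o_{2a}$, and \eqref{e:criterion} applies.

Under the hypotheses of (3), part (1) shows that
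\begin{equation}\label{e:middle}
\text{for $1\le i<\kappa$, $Q_{K,i}$ is linear in $z$, and it is zero unless $i\ge a$.}
\end{equation}
Let $\delta(y)=\dist(y',\cC)/|y|$. Combining Lemmas \ref{l:poly} and \ref{l:nondeg} with \eqref{e:middle}, we find that for large $y\in M$,
$$
\delta(y)\lesssim|y|^{-\kappa}+|y|^{-a}|\hat z|+|\hat z|^2 .
$$
Thus $\delta=O_\kappa$. Since $\delta\to0$ at infinity, $\delta^2=o_\kappa$. Finally $|f|/|y|^d\lesssim\delta^2$, so (3) follows from \eqref{e:criterion}.
\end{proof}

A functional with the property in Lemma \ref{l:orders}(3) is given by a change of weight together with a normal displacement of the cone. To make this precise, fix an orthonormal basis of real spherical harmonics $Y$ on $\St^2$, and extend each $Y$ to a homogeneous harmonic polynomial. Let $\cP_Y$ be the space of polynomials of the form $Y(X)\varphi(|X|^2,h)$. Then $\R[V]$ is the direct sum of the spaces $\cP_Y$.

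\begin{lemma}\label{l:represent}
Let $\tau$ be a linear functional on $\R[V]$ with $\tau(|y'|^2f)=\tau(f)$ for all $f$. Suppose that $\tau(f)=0$ for each homogeneous $f$ such that either $\deg f\not\equiv\kappa\pmod2$, or $f$ and $\nabla f$ vanish on $\Sigma$. Then
\begin{equation}\label{e:represent}
\tau(f)=\sum_Y\int\big(g_Yf+W_Y\cdot\nabla f\big)\,d\sigma ,
\end{equation}
where on $S_j$
$$
g_Y=Y(\omega)g_j,\qquad W_Y=Y(\omega)\theta_j^\perp ,
$$
for some $g_j\in\R$ and $\theta_j\in H$ depending on $Y$. Moreover, we can arrange that
$$
g_Y(-y)=(-1)^\kappa g_Y(y),\qquad W_Y(-y)=(-1)^{\kappa+1}W_Y(y).
$$
\end{lemma}

\begin{proof}
Let $f\in\cP_Y$ have the parity of $\kappa$. On each $S_j$, the functions $f$ and $\theta^\perp\cdot\nabla f$, $\theta\in H$, are constant multiples of $Y(\omega)$. Letting $\theta$ run through a basis of $H$, we obtain finitely many constants, each depending linearly on $f$.

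We can make $f$ homogeneous by multiplying its homogeneous parts by powers of $|y'|^2$. This changes neither the constants nor $\tau(f)$. If all the constants vanish, then the homogenized polynomial and its gradient vanish on $\Sigma$, so $\tau(f)=0$. Hence on these polynomials $\tau$ is a linear combination of the constants. This gives $g_Y$ and $W_Y$.

Symmetrizing under $y\mapsto-y$ gives the stated parities and makes the formula valid on all of $\cP_Y$. By orthogonality, the term of \eqref{e:represent} with index $Y$ vanishes on $\cP_{Y'}$ for $Y'\ne Y$.
\end{proof}

\section{Deformations inside the span of the cone}\label{s:inside}

In this section we prove the following proposition.

\begin{proposition}\label{p:inside}
After a translation of $\mu$, we have $\sigma_1(z)=0$, and $\sigma_\kappa$ vanishes on $\R[V]$ for all $1\le\kappa<2a$.
\end{proposition}

We argue by induction. Suppose that $1\le\kappa<2a$ and that $\sigma_1,\dots,\sigma_{\kappa-1}$ vanish on $\R[V]$. For $\kappa=1$ this holds for every choice of origin. By Lemmas \ref{l:sigma}(2) and \ref{l:orders}, the restriction of $\sigma_\kappa$ to $\R[V]$ satisfies the hypotheses of Lemma \ref{l:represent}. Fix a harmonic $Y$, of degree $\ell$. Let $g_j,\theta_j$ be the corresponding coefficients, and put
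$$
A_j=\theta_j\cdot\xi_j .
$$
The parity of $W_Y$ says that $\theta_{\bar\jmath}=(-1)^{\kappa+1+\ell}\theta_j$.

\subsection{The linearized equations}

Fix $i$. We define three piecewise polynomial functions of $u$. On the layer that comes from $S_j$, and with $c$ as in \eqref{e:uc}, they are
\begin{equation}\label{e:gbe}
g=g_jP_\ell(c),\qquad b=(\xi_i\cdot\theta_j-A_ju)P_\ell(c),\qquad e=\xi_j\cdot\theta_i-A_iu .
\end{equation}
We also let
$$
R(K)=\frac{K}{\beta_\kappa(K)}=\frac{(K+1)(K-1)\cdots(K+3-2\kappa)}{(K-1)(K-2)\cdots(K-\kappa+1)} .
$$
Here the numerator has $\kappa$ factors and the denominator has $\kappa-1$.

\begin{lemma}\label{l:linear}
For all even $K>\kappa$,
\begin{equation}\label{e:linear}
\int_0^1\big(g\,u^{K-\kappa}+(K-\kappa)\,b\,u^{K-\kappa-1}\big)\,du+R(K)\int_0^1e\,u^{K-1}\,du=0 .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:sigma}(3) to $Q_K$ and $f\in\cP_Y$. By \eqref{e:middle} and Lemma \ref{l:orders}(1), a term $\sigma_{\kappa-k}(fQ_{K,k})$ with $1\le k<\kappa$ can be nonzero only if $k\ge a$ and $\kappa-k\ge a$. This is impossible, since $\kappa<2a$.

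The polynomial $q_K$ differs from its restriction to $V$ by terms of degree at least $2$ in $z$, and it vanishes on $\Sigma$. So, by \eqref{e:represent},
$$
\int f\,\big(W_Y\cdot\nabla q_K+Q_{K,\kappa}\big)\,d\sigma=0 .
$$
Choose $f$ equal to $Y(\omega)$ on $S_i$ and to zero on the other spheres.

It remains to compute the two terms at $x\in S_i$. By \eqref{e:normal},
$$
W_Y\cdot\nabla q_K=\tfrac12KY(\omega)\int_{-1}^1e\,u^{K-1}du .
$$
Next apply \eqref{e:represent} to $y\mapsto(x\cdot y)^{K-\kappa}$, and use \eqref{e:normal} and the Funk--Hecke formula. The component of $Q_{K,\kappa}$ along $Y$ is
$$
\tfrac12\beta_\kappa(K)Y(\omega)\int_{-1}^1\big(g\,u^{K-\kappa}+(K-\kappa)\,b\,u^{K-\kappa-1}\big)\,du .
$$
Both integrands are even in $u$, and \eqref{e:linear} follows.
\end{proof}

We now separate \eqref{e:linear} into conditions on the individual layers. For a piecewise polynomial function $f$ and $0\le L<N/2$, let $[f]_L$ be the polynomial that represents $f$ just below $u_L$ minus the polynomial that represents it just above. The latter is taken to be zero when $L=0$. Derivatives are taken within each layer.

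\begin{lemma}\label{l:layers}
The functions in \eqref{e:gbe} satisfy the following.
\begin{enumerate}
\item $[b]_L(u_L)+u_L^\kappa\,[e]_L(u_L)=0$ for $0\le L<N/2$.
\item On each layer contained in $(0,1)$, the polynomial $g-b'$ has degree at most $\kappa-1$ and has the parity of $\kappa-1$ in $u$. Its coefficient of $u^{\kappa-1}$ is $-R(0)\,\xi_j\cdot\theta_i$, and $R(0)\ne0$.
\item $g_i=-2A_i$. If $\kappa\ge2$, then $A_i=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $(0,1)$ we have $f=\sum_L[f]_L\mathbf 1_{(0,u_L)}$. After an integration by parts, \eqref{e:linear} becomes $\sum_Lu_L^Kr_L(K)=0$, where, with $t=u_L$,
\begin{equation}\label{e:rL}
t^Kr_L(K)=t^{K-\kappa}[b]_L(t)+\int_0^t[g-b']_L\,u^{K-\kappa}du+R(K)\int_0^t[e]_L\,u^{K-1}du .
\end{equation}
Each $r_L$ is a rational function of $K$, and the numbers $u_L$ are positive and distinct. Hence every $r_L$ vanishes identically. Since $R(K)/K\to1$, letting $K\to\infty$ gives (1).

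For (2) we compare poles. Write $[g-b']_L=\sum_p\eta_pu^p$. The term $\eta_pu^p$ contributes
$$
\frac{\eta_p\,t^{p+1-\kappa}}{K-\kappa+p+1}
$$
to $r_L$, which has a pole at $K=\kappa-1-p$. The last term of \eqref{e:rL} contributes
$$
R(K)\Big(\frac{[e]_L(0)}K+\frac{t\,[e]_L'(0)}{K+1}\Big).
$$
The numerator of $R$ vanishes at $K=-1,1,3,\dots,2\kappa-3$. So this expression can have poles only at even integers in $[0,\kappa-1]$, and its residue at $0$ is $R(0)[e]_L(0)$. Therefore $\eta_p=0$ unless $\kappa-1-p$ is even and nonnegative, and $\eta_{\kappa-1}=-R(0)[e]_L(0)$. Summing over the layers from the top down gives (2).

For (3), consider the top layer. There $b=A_i(1-u)P_\ell(c)$ and $e=A_i(1-u)$, so
$$
\eta:=g-b'=(g_i+A_i)P_\ell(c)-A_i(1-c)P_\ell'(c).
$$
The identity $r_0\equiv0$ reads
$$
\int_0^1\eta\,u^{K-\kappa}\,du=-A_i\frac{R(K)}{K(K+1)} .
$$
Expanding both sides as $K\to\infty$ gives
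$$
\frac{\eta(1)}K+\frac{(\kappa-1)\eta(1)-\eta'(1)}{K^2}=-\frac{A_i}K+\frac{(\kappa-1)(\kappa-2)A_i}{2K^2}+O(K^{-3}).
$$
The first order terms give $g_i+A_i=\eta(1)=-A_i$. It follows that
$$
\eta'(1)=N(g_i+2A_i)P_\ell'(1)=0 .
$$
The second order terms then give $\kappa(\kappa-1)A_i=0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:inside}}

Since $g_j=-2A_j$ for all $j$, it suffices to show that all the $\theta_j$ vanish. We will use repeatedly that $\xi_i\cdot\xi_j\neq0$ and $\xi_{\bar\jmath}=-\xi_j$. In particular, for each $i$, the vectors $\xi_j$ with $\xi_i\cdot\xi_j>0$ span $H$.

\smallskip
\noindent\emph{The case $\kappa\ge2$.} By Lemma \ref{l:layers}(3), $A_j=g_j=0$ for all $j$. Suppose $\xi_i\cdot\xi_j>0$. On the corresponding layer,
$$
g-b'=-N(\xi_i\cdot\theta_j)P_\ell'(c).
$$
This polynomial is even or odd about the point $u=\xi_i\cdot\xi_j$. By Lemma \ref{l:layers}(2), it is also even or odd about $u=0$. Hence it is constant. So its coefficient of $u^{\kappa-1}$ is zero, which means that $\xi_j\cdot\theta_i=0$. Thus $\theta_i=0$.

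\smallskip
\noindent\emph{The case $\kappa=1$.} Here we need to translate. By Lemma \ref{l:sigma}(4), translation by $v\in V$ adds the normal part of $v$ to $\sum_YW_Y$. The tangential part, after an integration by parts on the spheres $S_j$, only changes the weights $g_Y$.

If $v\in H$, its normal part is $v^\perp$. So such a translation adds $v$ to every $\theta_j$ for the constant harmonic. If $v\in\R^3$, its normal part on $S_j$ is $-\rho^{-1}(v\cdot\omega)\xi_j^\perp$. So such a translation adds a common multiple of $\xi_j$ to $\theta_j$ for each harmonic of degree one. We may therefore translate $\mu$ so that
\begin{equation}\label{e:normalize}
\theta_1=0\ \text{ when }\ell=0,\qquad\qquad A_1=0\ \text{ when }\ell=1 .
\end{equation}

Now $R(0)=1$ and $g_j=-2A_j$. Thus Lemma \ref{l:layers}(2) says that, whenever $\xi_i\cdot\xi_j>0$,
\begin{equation}\label{e:kappa1}
\xi_j\cdot\theta_i=A_j\big(P_\ell(c)-cP_\ell'(c)\big)+N\big(\xi_i\cdot\theta_j-A_j\,\xi_i\cdot\xi_j\big)P_\ell'(c)
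\end{equation}
for all $c$.

If $\ell\ge2$, the coefficient of $c^\ell$ in \eqref{e:kappa1} gives $A_j=0$. The coefficient of $c^{\ell-1}$ then gives $\xi_i\cdot\theta_j=0$. Hence $\theta_j=0$.

If $\ell=0$, then \eqref{e:kappa1} reads $\xi_j\cdot\theta_i=\xi_j\cdot\theta_j$. Since $\theta_{\bar\jmath}=\theta_j$, this holds for all $i$ and $j$. So $\theta_i$ does not depend on $i$, and it is zero by \eqref{e:normalize}.

If $\ell=1$, put $\epsilon=1/N$. Equation \eqref{e:kappa1} reads
$$
\epsilon\,\xi_j\cdot\theta_i=\xi_i\cdot\theta_j-A_j\,\xi_i\cdot\xi_j .
$$
Combining it with the same equation for the pair $(j,i)$, we obtain
\begin{equation}\label{e:l1}
\xi_j\cdot\theta_i=\frac{A_i+\epsilon A_j}{1-\epsilon^2}\ \xi_i\cdot\xi_j\qquad\text{whenever }\xi_i\cdot\xi_j>0 .
\end{equation}
Take $i=1$ and descend through the layers in $(0,1)$. We claim that $A_j=0$ on each of them. For the top layer this is \eqref{e:normalize}. Suppose it holds for the layer just above $t=u_L\in(0,1)$. By \eqref{e:l1}, both $b$ and $e$ vanish on that layer. Let the layer just below $t$ come from $S_j$, so that $\xi_1\cdot\xi_j=t-\epsilon$, and $c=1$ at $u=t$. By Lemma \ref{l:layers}(1) and \eqref{e:l1},
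$$
0=b(t^-)+t\,e(t^-)=A_j\Big(\frac{(t-\epsilon)(1+\epsilon t)}{1-\epsilon^2}-t\Big)=A_j\,\frac{\epsilon(t^2-1)}{1-\epsilon^2} .
$$
So $A_j=0$, which proves the claim. Since $A_{\bar\jmath}=A_j$, all the $A_j$ vanish. By \eqref{e:l1}, so do all the $\theta_i$.

We have shown that $\sigma_1$ vanishes on $\R[V]$. By Lemma \ref{l:sigma}(4), a further translation by $v\in V^\perp$ preserves this and adds $v$ to $\sigma_1(z)$. We choose $v$ so that $\sigma_1(z)=0$. With the origin now fixed, the case $\kappa\ge2$ completes the induction. \qed

\section{Deformations orthogonal to the span of the cone}\label{s:transverse}

From now on $\mu$ is translated as in Proposition \ref{p:inside}.

\begin{proposition}\label{p:transverse}
We have $a=\infty$.
\end{proposition}

Suppose not. By Lemma \ref{l:a}, we then have $a\in\{1,2\}$ and
$$
E:=\sigma_{2a}(|z|^2)>0 .
$$
We first derive the equation of order $2a$, averaged over the cone. We then reach a contradiction separately for each value of $a$.

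\subsection{The second order equation}

The functional $\sigma_a$ describes the leading part of the coordinate $z$ on $M$. It is represented by a function on $\Sigma$.

\begin{lemma}\label{l:U}
There is a function $U\in L^2(\sigma;V^\perp)$ with $\|U\|_2^2\le E$ and $U(-y)=(-1)^{a+1}U(y)$ such that
$$
\sigma_a(zf)=\int Uf\,d\sigma\qquad\text{for all }f\in\R[V].
$$
\end{lemma}

\begin{proof}
Let $z_\alpha$ be a coordinate of $z$. Let $f\in\R[V]$ be homogeneous of degree $d\equiv a+1\pmod 2$, and let $D$ be a large even integer. By Cauchy--Schwarz,
$$
\cG_s\big(z_\alpha f|y|^{D+a-1-d}\big)^2\le\cG_s\big(z_\alpha^2|y|^{D+2a-2}\big)\,\cG_s\big(f^2|y|^{D-2d}\big).
$$
By Lemma \ref{l:orders}(1), the three expansions begin with $\gamma_Ds^{-D/2}$ times $\sigma_a(z_\alpha f)$, $\sigma_{2a}(z_\alpha^2)$, and $\sigma_0(f^2)$, respectively. Thus
$$
\sigma_a(z_\alpha f)^2\le\sigma_{2a}(z_\alpha^2)\int f^2d\sigma .
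$$
By Lemma \ref{l:orders}(1), multiplying $f$ by $|y'|^2$ changes neither side, so the inequality extends to all $f\in\R[V]$ of this parity. The Riesz representation theorem now gives $U$.
\end{proof}

Let $G(u)$ be the conditional mean of $U(x)\cdot U(y)$, given $x\cdot y=u$, with respect to $\sigma\otimes\sigma$. It is bounded, since $U$ is square integrable on each sphere $S_j$. It has the parity of $a+1$.

On the top layer $x$ and $y$ belong to the same sphere. So the Funk--Hecke formula gives $G=\sum_\ell\alpha_\ell P_\ell(c)$ there, with $\alpha_\ell\ge0$ and $\sum_\ell\alpha_\ell=\|U\|_2^2$. By Lemma \ref{l:legendre},
\begin{equation}\label{e:positive}
\text{if $G$ is smooth on the top layer up to $u=1$, then $G^{(k)}(1)\ge0$ for all $k$.}
\end{equation}

\begin{lemma}\label{l:second}
There are numbers $g_0,A\in\R$ and a bounded function $b$ on $(0,1)$, equal to $A(1-u)$ on the top layer, with the following property. For even $k\ge0$ let
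\begin{equation}\label{e:mk}
m_k=\frac{g_0-kE/2}{k+1}+k\int_0^1b\,u^{k-1}du .
\end{equation}
Then for all even $K\ge2a$,
\begin{equation}\label{e:second}
m_K-\frac{g_0}{K+1}+\beta_a(K)(K-a)\int_0^1G\,u^{K-a-1}du+\beta_{2a}(K)\,m_{K-2a}=0 .
\end{equation}
\end{lemma}

\begin{proof}
For homogeneous $f\in\R[V]$ of degree $d$, set
$$
\tau(f)=\sigma_{2a}(f)+\tfrac d2\,\sigma_{2a}(|z|^2f).
$$
Since $|y'|^2=|y|^2-|z|^2$, Lemmas \ref{l:sigma}(2) and \ref{l:orders}(2) give $\tau(|y'|^2f)=\tau(f)$. By Proposition \ref{p:inside} and Lemma \ref{l:orders}(2,3), $\tau$ satisfies the other hypotheses of Lemma \ref{l:represent} with $\kappa=2a$. Let $W$ be the vector field attached to the constant harmonic, and let $g_0=\tau(1)=\sigma_{2a}(1)$.

Let $b(u)$ be the conditional mean of $x\cdot W(y)$ given $x\cdot y=u$. This function is bounded and odd. By \eqref{e:normal}, on the top layer it is a constant multiple of $1-u$.

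For even $k$, consider the polynomial
$$
\varphi_k(y)=\int(x\cdot y)^kd\sigma(x).
$$
It belongs to $\R[V]$, it is invariant under rotations of $\R^3$, and it equals $1/(k+1)$ on $\Sigma$. So \eqref{e:represent} gives
$$
\tau(\varphi_k)=\frac{g_0}{k+1}+k\int_0^1b\,u^{k-1}du .
$$
By Lemma \ref{l:orders}(2), $\sigma_{2a}(|z|^2\varphi_k)=E/(k+1)$. Hence $\sigma_{2a}(\varphi_k)=m_k$.

Now apply Lemma \ref{l:sigma}(3) to $Q_K$, with $f=1$ and $\kappa=2a$. With $\beta_0=1$, this gives
$$
\sum_{i=0}^{2a}\beta_i(K)\,\sigma^x_{2a-i}\sigma^y_i\big((x\cdot y)^{K-i}\big)=\frac{g_0}{K+1} .
$$
The terms $i=0$ and $i=2a$ are $m_K$ and $\beta_{2a}(K)m_{K-2a}$. For $0<i<2a$, Proposition \ref{p:inside} and Lemma \ref{l:orders}(1) show that $\sigma_i$ sees only monomials that are linear in $z$, and sees those only if $i\ge a$. So the only other term is $i=a$. By Lemma \ref{l:U},
\begin{align*}
\sigma_a^x\sigma_a^y\big((x\cdot y)^{K-a}\big)&=(K-a)\iint(x\cdot y)^{K-a-1}\,U(x)\cdot U(y)\,d\sigma(x)\,d\sigma(y)\\
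&=(K-a)\int_0^1G\,u^{K-a-1}du .\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Proposition \ref{p:transverse}}

Fix any $t\in(u_1,1)$. If we replace $b$ by $A(1-u)$ on all of $(0,1)$, the terms of \eqref{e:second} change by $O(t^K)$. Note also that
$$
\int_0^1(1-u)u^{k-1}du=\frac1{k(k+1)} .
$$

\smallskip
\noindent\emph{The case $a=2$.} Here
$$
\beta_2(K)=\frac K{K+1},\qquad\beta_4(K)=\frac{K(K-2)}{(K+1)(K-5)} .
$$
Multiply \eqref{e:second} by $(K+1)/K$ and put $p=K-2$. For large even $p$ we obtain
$$
\int_0^1G\,u^{p-1}du=\frac E{2p}-\frac A{p(p+2)}+\frac{(p-2)E/2-g_0-A}{(p-1)(p-3)}+O(t^p).
$$
The third term on the right equals $\frac{c_1}{p-1}+\frac{c_3}{p-3}$ for some constants with $c_1+c_3=E/2$. Apply Lemma \ref{l:moments} to $u^3G$ minus the corresponding polynomial, and let $t\downarrow u_1$. We find that on the top layer
$$
G(u)=\frac{E-A}2+\frac A2u^2+\frac{c_1}u+\frac{c_3}{u^3} .
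$$
For $k\ge3$, \eqref{e:positive} gives
$$
0\le G^{(k)}(1)=(-1)^kk!\,\Big(c_1+\frac{(k+1)(k+2)}2\,c_3\Big).
$$
Taking $k$ large and of either parity, we get $c_3=0$ and then $c_1=0$. This contradicts $E>0$.

\smallskip
\noindent\emph{The case $a=1$.} Here $\beta_1(K)=\beta_2(K)=K/(K+1)$. Multiply \eqref{e:second} by $(K+1)/K$, and put $k=K-2$ and $\alpha=g_0+E/2$. For every even $k\ge0$ we obtain
\begin{equation}\label{e:a1}
\frac\alpha{k+1}-E+(k+1)\int_0^1G\,u^kdu+\int_0^1b\,\big((k+3)u^{k+1}+ku^{k-1}\big)\,du=0 .
\end{equation}
We will show that the top layer forces $\alpha\le0$, while the layers taken together force $\alpha>0$.

For large $k$, \eqref{e:a1} gives
$$
\int_0^1G\,u^kdu=\frac E{k+1}-\frac{\alpha+A}{(k+1)^2}-\frac A{(k+1)(k+2)}+O(t^k).
$$
By Lemma \ref{l:moments}, on the top layer
$$
G(u)=E+(\alpha+A)\log u-A(1-u).
$$
Thus $G''(1)=-(\alpha+A)$ and $G'''(1)=2(\alpha+A)$. By \eqref{e:positive}, $\alpha+A=0$. Then $A=G'(1)\ge0$, and therefore
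\begin{equation}\label{e:alphaneg}
\alpha\le0 .
\end{equation}

On the other hand, by linearity \eqref{e:a1} shows that every even polynomial $f$ satisfies
$$
\alpha\int_0^1f\,du-Ef(1)+\int_0^1(uf)'\,G\,du+\int_0^1\big((1+u^2)f'+3uf\big)\,b\,du=0 .
$$
By approximation, the same holds for every even $f\in C^1[-1,1]$. Choose $f(u)=(1+u^2)^{-3/2}$. Then $(1+u^2)f'+3uf=0$, so the unknown function $b$ drops out. Let
$$
\chi(u)=(uf)'=\frac{1-2u^2}{(1+u^2)^{5/2}} .
$$
Since $\int_0^1f\,du=1/\sqrt2$ and $f(1)=1/(2\sqrt2)$, we obtain
\begin{equation}\label{e:alpha}
\frac\alpha{\sqrt2}=\frac E{2\sqrt2}-\iint\chi(x\cdot y)\,U(x)\cdot U(y)\,d\sigma(x)\,d\sigma(y).
\end{equation}

We claim that
\begin{equation}\label{e:chi}
\tfrac13\le\chi(u)+u^2\le1\qquad\text{for }|u|\le1 .
\end{equation}
To see this, write $w=u^2$. If $w\le\frac12$, then $0\le\chi\le1-2w$. This gives the upper bound, and it gives the lower bound when $w\ge\frac13$. If $w\le\frac13$, then $(1+w)^{5/2}\le3$, so $\chi+w\ge\frac13(1-2w)+w\ge\frac13$. Finally, if $w\ge\frac12$, then $(1+w)^{5/2}\ge2$. So $\frac12-w\le\chi\le0$, which gives both bounds.

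By \eqref{e:chi}, we can write
$$
\chi(u)=\tfrac23-u^2+r(u),\qquad|r|\le\tfrac13 .
$$
The constant contributes nothing to the double integral in \eqref{e:alpha}, because $\int U\,d\sigma=\sigma_1(z)=0$ by Proposition \ref{p:inside}. The term $-u^2$ contributes
$$
-\Big|\int y\otimes y\otimes U(y)\,d\sigma(y)\Big|^2\le0 .
$$
The term $r$ contributes at most $\frac13\|U\|_2^2\le\frac13E$. Hence
$$
\frac\alpha{\sqrt2}\ge\Big(\frac1{2\sqrt2}-\frac13\Big)E>0 ,
$$
which contradicts \eqref{e:alphaneg}. \qed

\section{The classification and its consequences}

\subsection{Proof of Theorem \ref{t:main}}

Let $\mu$ be $3$-uniform. If its tangent at infinity $\lambda$ is flat, then $\mu$ is flat by Theorem \ref{t:preiss}. Otherwise, translate $\mu$ as in Proposition \ref{p:inside}. By Proposition \ref{p:transverse} and Lemma \ref{l:a}, we have $a=\infty$ and $M\subset V$. So Proposition \ref{p:inside} shows that $\sigma_\kappa=0$ for every $\kappa\ge1$.

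Thus $Q_K=q_K$ for all $K$. By Lemma \ref{l:poly} and \eqref{e:zeroset}, $M\subset\cC$. Since both measures are $3$-uniform with the same constant,
$$
\mu(B(x,r))=\lambda(B(x,r))\qquad\text{for all }x\in M\text{ and }r>0 .
$$
Differentiation of measures gives $\mu=\lambda\restr M$. The same identity then gives $\lambda(B(x,r)\setminus M)=0$ for all $r$, and so $\mu=\lambda$.

Hence $\mu$ is conical. The equivalence of (1) and (2) now follows from Theorem \ref{t:nimer}. \qed

\subsection{Proofs of Corollaries \ref{c:finite} and \ref{c:tangents}}

\begin{proof}[Proof of Corollary \ref{c:finite}]
The cone $\cC_Z$ is smooth away from its vertex. When $N\ge2$, removing the vertex disconnects it, so the vertex is singular. This proves (1).

For a given $N$, a layered set has only finitely many possible Gram matrices. So for (2) it suffices to bound $N$ in terms of $n$. The surface $\St^2\times Z\subset\R^n$ is a union of unit spheres. By \eqref{e:archimedes}, it has area $\pi r^2$ in every ball of radius $r\le2\sqrt N$ centered on it. Translate it so that it contains $\St^2\times\{0\}$. If $N$ could be arbitrarily large, a weak-$*$ limit of the area measures would be $2$-uniform, and its support would contain a round $2$-sphere. This contradicts Theorem \ref{t:preiss}(1).

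For (3), let $Z\subset\R^2$ be layered, with Gram matrix $\mathsf G$. Then
$$
\operatorname{tr}\mathsf G=N(N-1),\qquad\operatorname{tr}\mathsf G^2=\tfrac13N^2(N^2-1).
$$
Since $\mathsf G$ has rank at most two, $(\operatorname{tr}\mathsf G)^2\le2\operatorname{tr}\mathsf G^2$. This gives $N\le5$. As $N$ is even or equal to $1$, we get $N\in\{1,2,4\}$. In each case the identity $Z=-Z$ determines the Gram matrix up to relabeling.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:tangents}]
Fix $x\in\spt\mu$. Let $\cT$ be the set of weak-$*$ limits, as $r\downarrow0$, of the measures
$$
E\mapsto r^{-3}\mu(x+r\Lambda(x)E).
$$
Every element of $\Tan_\Lambda(\mu,x)$ is a multiple of an element of $\cT$. The set $\cT$ is compact and connected, and it is invariant under $\nu\mapsto t^{-3}T_{0,t}[\nu]$. By the hypotheses, its elements are $3$-uniform with a common constant, and their supports contain $0$.

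If one element of $\cT$ is flat, then all of them are. This is Preiss' connectedness argument, see \cite[Lemma 2.13 and Theorem 3.5]{cgtw}.

Suppose instead that no element is flat. By Theorem \ref{t:main}, each element is a cone. Its vertex must be $0$, since otherwise its blow-up at $0$ would be a flat element of $\cT$. By Corollary \ref{c:finite}(2), $\cT$ is then contained in finitely many orbits of the orthogonal group. These orbits are compact and disjoint, and $\cT$ is connected. So $\cT$ lies in one of them.
\end{proof}

\end{document}
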